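# Uniqueness beyond the Girsanov threshold for fractional SDEs and the stochastic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an SDE with bounded measurable drift and additive fractional Brownian noise is well posed in law for every Hurst parameter $H\in(0,1)$, and strongly well posed in dimension one. The same theorem covers distributional drifts and gives strong well-posedness of skew fractional Brownian motion for all $H<1/2$. We also prove pathwise uniqueness for the stochastic heat equation with drift of any Besov–Hölder regularity above $-3/2$. The proofs use Lê's stochastic sewing to show that two solutions started together separate by $o(h)$ in time $h$. A self-improving gradient bound allows these local errors to be added.

## 1. Introduction

Let $B$ be a $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H\in(0,1)$. We study
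$$X_t=x+\int_0^t b_r(X_r)\,dr+B_t,\qquad t\in[0,1],\tag{1.1}$$
and the stochastic heat equation on $\mathbb T=\mathbb R/\mathbb Z$, driven by space-time white noise,
$$\partial_tU=\tfrac12\partial_x^2U+b(U)+\dot W.\tag{1.2}$$

### 1.1. Previously known results

**Besov–Hölder drifts.** Equation (1.1) is strongly well posed for $b\in C^\alpha=B^\alpha_{\infty,\infty}$ when $\alpha>1-\frac1{2H}$ [NO, CG, GG]. Weak solutions exist when $\alpha>\frac12-\frac1{2H}$ [GG]. For $H\le\frac12$ and time-independent $b$, Butkovsky and Mytnik [BM] proved weak uniqueness in this larger range. For $d=1$ they also obtained pathwise uniqueness for a range of $\alpha$ below $1-\frac1{2H}$. They left $H>\frac12$ and finite Besov integrability for future work.

**Bounded drifts, $H>1/2$.** Here the condition $\alpha>1-\frac1{2H}$ of Nualart and Ouknine excludes discontinuous drifts. Uniqueness in law was recently obtained for $H<(1+\sqrt5)/4$ [W]. Sönmez and Mishura [SM] proved pathwise uniqueness for the sign drift. Hess-Childs and Rowan [HR] showed that pathwise uniqueness can fail for $d=2$.

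**Measure drifts.** Weak solutions exist for $H<1/(d+1)$ [BLMy], whereas the uniqueness theory of [BM] requires $H<1/(2d+1)$. For skew fBm ($d=1$, $b=c\delta_0$), the works [CG, ART, BLMy, BM] leave uniqueness open for $1/3\le H<1/2$. The recent theorem of Butkovsky, Lê and Matsuda [BLMa] covers $L^1(\mathbb R)$ drifts for $H<1/3$.

**The heat equation.** Pathwise uniqueness for (1.2) is known for $b\in C^\alpha$ with $\alpha>-1$, and in some endpoint spaces containing finite measures [ABLM]. For $\alpha>-3/2$, weak existence [ABLM] and weak uniqueness [BM] are known.

### 1.2. New results

We assume, as usual, that $B_t=\int_0^tK_H(t,r)\,dW_r$, where $W$ is a Brownian motion for a complete filtration $(\mathcal F_t)$ and $K_H$ is the standard Volterra kernel. Write $E_s=E[\,\cdot\,|\mathcal F_s]$, $\|\xi\|_q=(E|\xi|^q)^{1/q}$ and $\|\xi\|_{q|s}=(E_s|\xi|^q)^{1/q}$.

Let $P_\lambda$ be convolution with the centred Gaussian density $\mathsf n_\lambda$ of covariance $\lambda I$. For $\alpha<0$ and a measurable family of distributions $(b_t)$, put
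$$\|b\|_{\alpha,p}=\sup_{t}\sup_{0<\lambda\le1}\lambda^{-\alpha/2}\|P_\lambda b_t\|_{L^p}.$$
This is an equivalent norm on $L^\infty_tB^\alpha_{p,\infty}$. Call a Borel vector field *smooth* if it is smooth in space and it and each spatial derivative are bounded. If $\|b\|_{\alpha,p}<\infty$, the fields $b^n=P_{1/n}b$ are smooth, and
$$\|b^n\|_{\alpha,p}\le\|b\|_{\alpha,p},\qquad \|b^n-b\|_{\alpha',p}\to0\quad(\alpha'<\alpha).$$

A *solution* of (1.1) is a continuous adapted process $X=\psi+B$ such that
$$\sup_{t}\Big|\psi_t-x-\int_0^tb^n_r(X_r)\,dr\Big|\to0\quad\text{in probability}.$$
As is customary for distributional drifts, we work in a regularity class. A solution is *admissible* if there are constants $K$ and $\theta>H$ such that, for all $s<t$:

- **(A1)** $\|\psi_t-\psi_s\|_2\le K(t-s)^{(1+H)/2}\,t^{-Hd/p}$;
- **(A2)** if $p<\infty$, then $E_s|\psi_t-\psi_s|\le K(t-s)^\theta$ a.s.

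For $p=\infty$ this class contains the class used in [BM].

**Theorem 1.** Let $H\in(0,1)$, $p\in[2,\infty]$, $\alpha<0$ and $\|b\|_{\alpha,p}<\infty$. Assume
$$\alpha>\frac12-\frac1{2H},\qquad \alpha-\frac dp>1-\frac1H.\tag{1.3}$$
Let $X^n$ solve (1.1) with drift $b^n$.

1. An admissible weak solution exists.
2. For every admissible solution $X$, $(X^n,B)\to(X,B)$ in law. In particular, the law of $(X,B)$ is unique.
3. If $d=1$, every admissible solution satisfies $E|X_t-X^n_t|\to0$ for all $t$. Hence it is strong and pathwise unique.

The second inequality in (1.3) is the scaling-subcriticality condition. By Besov embedding, the theorem covers $b\in L^q(\mathbb R^d)$ for all $q\ge1$ with $d/q<1/H-1$, the optimal existence range of [BLMy].

**Corollary 2.** Let $b$ be bounded and Borel, and let $H\in(0,1)$. Then (1.1), understood classically, has a weak solution, unique in law among all weak solutions. If $d=1$, the solution is strong and pathwise unique.

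By [HR], the last assertion fails for $d=2$ and $H>1/2$. Since the joint law of $(X,B)$ is unique, the equations constructed there have no strong solution.

**Corollary 3.** Let $b$ be a finite $\mathbb R^d$-valued measure and $H<1/(d+1)$. Among solutions for which $X-B$ has finite variation, weak existence and uniqueness hold. If $d=1$, strong existence and pathwise uniqueness hold. In particular, for all $c\in\mathbb R$ and $H<1/2$, the equation
$$dX_t=c\,\delta_0(X_t)\,dt+dB_t$$
has a pathwise unique strong solution, with no restriction on the solution class.

For (1.2), let $U_0$ be a bounded Borel function. Let $\mathcal S_t$ be the heat semigroup on $\mathbb T$, and put $O^s_t=\int_s^t\mathcal S_{t-r}\,dW_r$ and $O=O^0$. A solution is an adapted field $U=\psi+O$, continuous on $(0,1]\times\mathbb T$, such that for each $(t,x)$
$$\psi_t(x)=\mathcal S_tU_0(x)+\lim_n\int_0^t\mathcal S_{t-r}[b^n(U_r)](x)\,dr\quad\text{in probability}.$$
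It is *admissible* if $\sup_x\|\psi_t(x)-\mathcal S_{t-s}\psi_s(x)\|_2\le K(t-s)^{5/8}$ for all $s<t$. Admissible weak solutions exist for $b\in C^\alpha$, $\alpha>-3/2$ [ABLM, Theorem 2.6].

**Theorem 4.** If $b\in C^\alpha(\mathbb R)$ with $-3/2<\alpha<0$, then every admissible solution of (1.2) is strong, and admissible solutions are pathwise unique.

### 1.3. Method

Lê's idea [L1] is to split each dyadic refinement of a Riemann sum into a predictable part and a martingale. Only the first needs a local exponent above $1$; for the second, an exponent above $1/2$ suffices.

Usually this is used to prove that the averaged drift is Lipschitz, which fails in our range. We prove only a square-root bound, in the spirit of Yamada and Watanabe. It gives a local error of order $h^{1+\varepsilon}$ (Section 4).

To add the local errors, we show that the mollified equations depend on their starting point in a uniformly Lipschitz way *in law* (Section 5). That argument is a dual form of the density method of [FP, DR]. For scalar equations, monotonicity turns it into a pathwise $L^1$ bound.

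## 2. Tools

For $I=[u,v]$, let $m$ denote its midpoint and $I_-,I_+$ its halves. Let $\mathcal D_n(J)$ be the partition of an interval $J$ into $2^n$ equal intervals.

The first lemma is Lê's argument with the square function kept inside the expectation. In this form it also holds in $L^1$.

**Lemma 5 (stochastic sewing).** For each dyadic subinterval $I=[u,v]$ of $J$, let $A_I$ be bounded and $\mathcal F_v$-measurable. Put
$$\delta A_I=A_I-A_{I_-}-A_{I_+},\qquad R_I=E_u\delta A_I,$$
$$Q_n=\Big(\sum_{I\in\mathcal D_n(J)}|A_I|^2\Big)^{1/2},\qquad \Sigma_n=\sum_{I\in\mathcal D_n(J)}|R_I|.$$
Let $A^{(n)}_r$ be the sum of $A_I$ over the $I\in\mathcal D_n(J)$ lying to the left of $r$. Suppose $A^{(n)}_r\to\mathcal A_r$ in probability at each dyadic point $r$, where $\mathcal A$ is continuous. Then, for $q\in\{1,2\}$ and $s\le\min J$,
$$\Big\|\sup_J|\mathcal A|\Big\|_{q|s}\le C\sum_{n\ge0}\big(\|Q_n\|_{q|s}+\|\Sigma_n\|_{q|s}\big).$$
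The same holds for unconditional norms.

*Proof.* We have $|A^{(0)}_r|\le Q_0$. The difference $A^{(n+1)}_r-A^{(n)}_r$ is a partial sum of the $-\delta A_I$, $I\in\mathcal D_n(J)$, plus at most one term bounded by $Q_{n+1}$.

Partial sums of the $R_I$ are bounded by $\Sigma_n$. The variables $\delta A_I-R_I$ are martingale differences whose square function is at most $Q_n+\sqrt2Q_{n+1}+\Sigma_n$. Apply the Burkholder–Davis–Gundy inequality, sum over $n$, and use continuity of $\mathcal A$. ∎

**Lemma 6 (interpolation).** Let $\gamma>H>0$, and let $N$ be an integer with $\gamma(1-1/N)>H$. Let $\mathcal V:\mathbb R\to\mathbb R$. Suppose that for each $\tau\in(0,1]$ there is $\mathcal V_\tau\in C^N(\mathbb R)$ with
$$\|\mathcal V-\mathcal V_\tau\|_\infty\le a\tau^\gamma,\qquad \|\mathcal V_\tau^{(j)}\|_\infty\le M\tau^{-Hj}\quad(1\le j\le N).$$
Then $\operatorname{Lip}\mathcal V\le M+Ca^{1-1/N}M^{1/N}$.

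*Proof.* The Landau–Kolmogorov inequality states that $\|f'\|_\infty\le C\|f\|_\infty^{1-1/N}\|f^{(N)}\|_\infty^{1/N}$. Hence
$$\|(\mathcal V_{\tau/2}-\mathcal V_\tau)'\|_\infty\le Ca^{1-1/N}M^{1/N}\tau^{\gamma(1-1/N)-H}.$$
Sum over $\tau=2^{-k}$ and add $\|\mathcal V_1'\|_\infty$. ∎

Put $B^s_r=\int_s^rK_H(r,u)\,dW_u$ for $r\ge s$, and $B^s_r=0$ for $r\le s$. We use the following standard facts ([N, Chapter 5], [L1, Section 6]). The processes $B$ and $W$ generate the same filtration. The process $B^s$ has a continuous version and is independent of $\mathcal F_s$, while $B-B^s$ is $\mathcal F_s$-measurable. The covariance of $B^s_r$ is $\sigma^2(s,r)I$, where
$$c(r-s)^H\le\sigma(s,r)\le(r-s)^H.$$

**Lemma 7.** Fix a smooth $\chi_0$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $s\in[0,1]$ and $\tau\in(0,1]$, let $\chi(r)=\chi_0((r-s)/\tau)$. There is a centred Gaussian vector $G$ of covariance $\nu^2I$, with $\nu\le C\tau^{-H}$, such that
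$$E\Psi(B^s)=E\big[\Psi(B^s-z\chi)\,e^{z\cdot G-\nu^2|z|^2/2}\big]$$
for all $z\in\mathbb R^d$ and all $\Psi$ with $\Psi(B^s)$ integrable.

*Proof.* Work in one coordinate. For $Y=\sum c_jB_{t_j}$, put $\mu(\xi)=\sum c_j(e^{it_j\xi}-1)$. The spectral representation of fBm and Fourier inversion give
$$EY^2=c_H\int|\mu(\xi)|^2|\xi|^{-1-2H}d\xi,\qquad \sum c_j\chi(t_j)=\frac1{2\pi}\int\frac{\mu(\xi)}{i\xi}\widehat{\chi'}(\xi)\,d\xi.$$
Since $\int|\xi|^{2H-1}|\widehat{\chi'}|^2d\xi=C\tau^{-2H}$, the second expression is at most $C\tau^{-H}\|Y\|_2$ in absolute value.

By Riesz's theorem there is $G$ in the closed linear span of $B$ with $\|G\|_2\le C\tau^{-H}$ and $E[GB_r]=\chi(r)$. As $\chi=0$ on $[0,s]$, $G$ is independent of $\sigma(B_r:r\le s)=\sigma(W_r:r\le s)$. Thus $E[GB^s_r]=\chi(r)$, and the claim is the Cameron–Martin formula. ∎

**Lemma 8 (moments and densities).** Let $\varphi$ be continuous and adapted on $J$. Suppose $E_u|\varphi_v-\varphi_u|\le K(v-u)^\theta$ for $u<v$ in $J$, where $\theta>H$ and $K|J|^{\theta-H}\le N$. Then
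$$\|\varphi_v-\varphi_u\|_{q|u}\le C_qK(v-u)^\theta\qquad(q<\infty).\tag{2.1}$$
Moreover, for $s<r$ in $J$ and Borel $f\ge0$,
$$E_sf(B_r+\varphi_r)\le C_{N,\theta}(r-s)^{-Hd}\|f\|_{L^1}.\tag{2.2}$$

*Proof.* The first bound is the John–Nirenberg inequality (cf. [L2]), whose proof we recall. Put $a=K(v-u)^\theta$. Discretisation and Fatou's lemma give $E_\tau|\varphi_v-\varphi_\tau|\le a$ for stopping times $\tau\in[u,v]$. Hence $E_\tau|\varphi_{\tau'}-\varphi_\tau|\le2a$ for stopping times $\tau\le\tau'\le v$. Each successive displacement by $4a$ therefore has conditional probability at most $1/2$. This proves (2.1).

For (2.2), put
$$r_k=r-2^{-k}(r-s),\quad \ell_k=(r-r_k)^H,\quad \sigma_k=\sigma(r_k,r),\quad Y_k=E_{r_k}B_r+\varphi_{r_k}.$$
Given $\mathcal F_s$, the variable $B_r+\varphi_{r_k}$ has density $\pi_k(y)=E_s\mathsf n_{\sigma_k^2}(y-Y_k)$. Let $M_k=\sup_y\|\pi_k(y)\|_{L^\infty(\Omega)}$, so that $M_0\le C\ell_0^{-d}$.

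With $G=E_{r_{k+1}}B_r-E_{r_k}B_r$ and $\Delta=\varphi_{r_{k+1}}-\varphi_{r_k}$, we have
$$\pi_{k+1}(y)-\pi_k(y)=E_s\big[\mathsf n_{\sigma_{k+1}^2}(y-Y_k-G-\Delta)-\mathsf n_{\sigma_{k+1}^2}(y-Y_k-G)\big].$$
The kernel $\varrho(z)=\ell_k^{-d}(1+|z|/\ell_k)^{-d-1}$ satisfies
$$|\nabla\mathsf n_{\sigma_{k+1}^2}|\le C\ell_k^{-1}\varrho,\qquad \varrho(z+z')\le\varrho(z)(1+|z'|/\ell_k)^{d+1},\qquad \varrho\le C\varrho*\mathsf n_{\sigma_k^2}.$$
Together with (2.1), these give
$$|\pi_{k+1}-\pi_k|(y)\le CE_s\Big[\varrho(y-Y_k)\,E_{r_k}\Big\{\frac{|\Delta|}{\ell_k}\Big(1+\frac{|G|+|\Delta|}{\ell_k}\Big)^{d+1}\Big\}\Big]\le C_N2^{-k(\theta-H)}M_k.$$
Thus $\sup_kM_k\le C_{N,\theta}M_0$. Letting $k\to\infty$ proves (2.2) for $f\in C_c$, and hence for Borel $f\ge0$. ∎

## 3. A priori estimates

Assume (1.3), write $\|g\|=\|g\|_{\alpha,p}$, and put
$$\beta=1+\alpha H,\qquad \eta=\frac{Hd}p,\qquad \gamma=\beta-\eta,\qquad \kappa=\gamma-H,\qquad \varepsilon=\beta-\frac{1+H}2.$$
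Condition (1.3) says exactly that $\varepsilon>0$ and $\kappa>0$. For $I=[u,v]$ and $s\le u$, let
$$\omega_s(I)=|I|^\beta(v-s)^{-\eta}.$$
Then $\omega_s(I)\ge|I|$ and $\omega_u(I)=|I|^\gamma$. Moreover, for some $c>0$,
$$\sum_{I\in\mathcal D_n(J)}|I|^{-H}\omega_s(I)^2\le C2^{-cn}|J|^{-H}\omega_s(J)^2.\tag{3.1}$$
Indeed, the $j$th right endpoint is at distance at least $j2^{-n}(\max J-s)$ from $s$. Also $\sum_{j=1}^{2^n}(j2^{-n})^{-2\eta}\le C(n+1)2^{n\max(1,2\eta)}$, and $2\beta-H>\max(1,2\eta)$.

Say that a continuous adapted process $\varphi$ has *property $D(M)$* on an interval if
$$\|f(B_r+\varphi_u)\|_{2|s}\le M(r-s)^{-\eta}\|f\|_{L^p}$$
for all continuous $f\in L^p$ and all $s\le u\le r$ in that interval with $s<r$. For $p=\infty$ this always holds with $M=1$. For $p<\infty$ it holds under the hypotheses of Lemma 8, with $M=M(N,\theta)$: apply (2.2) to $|f|^p$ and $\varphi_{\cdot\wedge u}$.

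### 3.1. The germ

For smooth $g$, $I=[u,v]$ and $\mathcal F_u$-measurable $\xi$, define
$$a_I(\xi)=E_u\int_Ig_r(B_r+\xi)\,dr,$$
$$\Lambda_I(\xi)=|I|^H\int_I(r-u)^{-H}E_u\big|P_{\sigma^2(u,r)/2}\,g_r\big|(B_r+\xi)\,dr.$$
Then
$$|a_I(\xi)|\le C\Lambda_I(\xi),\qquad |a_I(\xi)-a_I(\xi')|\le C\Big(1\wedge\frac{|\xi-\xi'|}{|I|^H}\Big)\big(\Lambda_I(\xi)+\Lambda_I(\xi')\big).\tag{3.2}$$
To see this, let $\sigma=\sigma(u,r)$ and $g^*=P_{\sigma^2}|P_{\sigma^2/2}g_r|$. Comparing Gaussian kernels gives $|P_{\sigma^2}g_r|\le Cg^*$, and $|\nabla P_{\sigma^2}g_r(y')|\le C\sigma^{-1}g^*(y)$ when $|y-y'|\le\sigma$. Consequently, for all $y,y'$,
$$|P_{\sigma^2}g_r(y)-P_{\sigma^2}g_r(y')|\le C(1\wedge|y-y'|/\sigma)\,(g^*(y)+g^*(y')).$$
Take $y=E_uB_r+\xi$ and $y'=E_uB_r+\xi'$, and integrate in $r$.

If $\varphi$ has property $D(M)$ and $s\le u'\le u$, then
$$\|\Lambda_I(\varphi_{u'})\|_{2|s}\le CM\|g\||I|^H\int_u^v(r-u)^{\alpha H-H}(r-s)^{-\eta}dr\le CM\|g\|\,\omega_s(I).\tag{3.3}$$
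The last step uses $r-s\ge(v-s)(r-u)/|I|$ and $\kappa>0$.

We shall sew $A_I=a_I(\varphi_u)$. Its Riemann sums converge in probability to $\int g_r(B_r+\varphi_r)\,dr$. Indeed, removing $E_u$ changes the summands by martingale differences of size $O(|I|)$, and $\varphi$ is continuous. For this germ,
$$R_I=E_u\big[a_{I_+}(\varphi_u)-a_{I_+}(\varphi_m)\big].$$
By (3.2), (3.3) and Cauchy–Schwarz,
$$E_s|R_I|\le CM\|g\|\,|I|^{-H}\omega_s(I)\,\|\varphi_m-\varphi_u\|_{2|s}\qquad(s\le u).\tag{3.4}$$

### 3.2. Uniform bounds

For $s_0\le S<T$, let $[\varphi]_{s_0,S,T}$ be the least $K$ such that
$$\|\varphi_v-\varphi_u\|_{2|s}\le K\omega_s([u,v])\quad\text{a.s., for all }[u,v]\subset[S,T],\ s\in[s_0,u].$$

**Lemma 9.** Suppose $\varphi$ has property $D(M)$ on $[s_0,T]$ and $K=[\varphi]_{s_0,S,T}<\infty$. For smooth $g$, $J\subset[S,T]$ and $s\in[s_0,\min J]$,
$$\Big\|\sup_{t\in J}\Big|\int_{\min J}^tg_r(B_r+\varphi_r)\,dr\Big|\Big\|_{2|s}\le C_1M\|g\|(1+K|J|^\kappa)\,\omega_s(J).$$

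*Proof.* By homogeneity assume $M\|g\|=1$. We apply Lemma 5 with $q=2$. By (3.1)–(3.3), $E_sQ_n^2\le C2^{-cn}\omega_s(J)^2$.

Since $\omega_{s'}(I_-)\le\omega_{s'}(I)$, (3.4) gives $E_{s'}|R_I|\le CK|I|^{-H}\omega_{s'}(I)^2$ for every $s'\in[s_0,\min I]$. Hence, for any left endpoint $u'$ of the partition $\mathcal D_n(J)$,
$$E_s\Sigma_n\le CK2^{-cn}|J|^{-H}\omega_s(J)^2,\qquad E_{u'}\sum_{\min I\ge u'}|R_I|\le CK|J|^{2\gamma-H}.$$
For the second bound, translate the intervals so that $u'$ becomes $\min J$, and use (3.1) with $s=\min J$.

Order the intervals from left to right. Then $\Sigma_n^2\le2\sum_I|R_I|\sum_{I'\ge I}|R_{I'}|$, and $R_I$ is $\mathcal F_{\min I}$-measurable. The two bounds therefore multiply to give
$$E_s\Sigma_n^2\le CK^2\,2^{-cn}|J|^{2\kappa}\omega_s(J)^2.$$
Lemma 5 concludes the proof. ∎

Suppose $\varphi$ has property $D(M)$ on $[s_0,T]$ and solves $\dot\varphi_r=g_r(B_r+\varphi_r)$ on $[S,T]$. Then $[\varphi]_{s_0,S,T}\le\|g\|_\infty<\infty$, and absorption in Lemma 9 yields
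$$[\varphi]_{s_0,S,T}\le2C_1M\|g\|\qquad\text{whenever }2C_1M\|g\|(T-S)^\kappa\le1.\tag{3.5}$$

**Lemma 10.** There is $K_0$, independent of $n$ and $S$, such that every adapted solution of $\dot\varphi_r=b^n_r(B_r+\varphi_r)$ on $[S,1]$ satisfies $[\varphi]_{S,S,1}\le K_0$. In particular,
$$\|\varphi_v-\varphi_u\|_{2|u}\le K_0(v-u)^\gamma.\tag{3.6}$$
The same holds with $B$ replaced by $w+B^s$, for any $s\le S$ and any deterministic continuous path $w$.

*Proof.* Let $k(h)$ be the least constant such that $E_u|\varphi_v-\varphi_u|\le k(h)(v-u)^\gamma$ whenever $v-u\le h$. Then $k(h)\le\|b^n\|_\infty$ and $k(2h)\le2k(h)$. Let $M=M(4,\gamma)$, and choose $h_0\le1$ with $2C_1M\|b\|h_0^\kappa\le1$.

Suppose $2h\le h_0$ and $k(h)h^\kappa\le1$. Then $k(2h)(2h)^\kappa\le4$, so $D(M)$ holds on intervals of length at most $2h$. By (3.5),
$$[\varphi]_{s,s,t}\le2C_1M\|b\|\qquad(t-s\le2h).$$
It follows that $k(2h)(2h)^\kappa\le1$. Starting from $h=2^{-j}h_0$ with $j$ large, induction gives the displayed bound for all $t-s\le h_0$.

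For general $s\le u<v$, cut $[u,v]$ into $\lceil1/h_0\rceil$ equal pieces. For a piece ending at $v'$, first condition at time $\max(s,v'-h_0)$. This time is at distance at least $(v-s)/\lceil1/h_0\rceil$ from $v'$. Summing over the pieces proves the bound.

Lemmas 8 and 9 use only the conditional Gaussian structure of the noise on the interval considered. On $[S,1]$ this structure is the same for $w+B^s$ and $B$. ∎

## 4. The local error

Let $\Phi_{s,t}(y,w)$ be the flow of $\dot\varphi_t=b^n_t(\varphi_t+w_t)$. We suppress its dependence on $n$.

**Proposition 11.** Let $X=\psi+B$ be admissible and $\delta\in(0,1)$. There are $C_\delta,h_1>0$ and $e_n\to0$ such that, for $\delta\le s<t\le1$ with $h=t-s\le h_1$,
$$E\sup_{r\in[s,t]}|\psi_r-\Phi_{s,r}(\psi_s,B)|\le C_\delta h^{1+\varepsilon}+e_n.$$

*Proof.* Constants here may depend on $\delta$, but not on $n,s,t$. Let $\varphi=\psi$ on $[0,s]$ and $\varphi_r=\Phi_{s,r}(\psi_s,B)$ for $r\ge s$.

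If $p<\infty$, then (A2) and (3.6) show that $\psi$ and $\varphi$ satisfy the hypothesis of Lemma 8 with exponent $\theta\wedge\gamma$ and a uniform constant. So, for every $p$, both have property $D(M)$ on $[0,1]$ with a uniform $M$. By (3.5), $[\varphi]_{0,s,t}\le C$ if $h_1$ is small.

Together with (A1), this gives $\|\zeta_v-\zeta_u\|_2\le C|I|^{(1+H)/2}$ for $\zeta\in\{\psi,\varphi\}$ and $I=[u,v]\subset[s,t]$. Write $R_I^\zeta$ for the predictable term of the germ $a_I(\zeta_u)$. By (3.3) and (3.4), conditioned at time $0$,
$$\|\Lambda_I(\zeta_u)\|_2\le C\|g\||I|^\beta,\qquad E|R^\zeta_I|\le C\|g\||I|^{1+\varepsilon}.\tag{4.1}$$

*Mollification error.* For $\zeta=\psi$, (4.1) holds for all $I\subset[\delta,1]$. It also holds with $\alpha$ replaced by a slightly smaller $\alpha'$ satisfying (1.3), and with the corresponding $\beta,\varepsilon$. Lemma 5 with $q=1$ gives
$$E\sup_{r\in[\delta,1]}\Big|\int_\delta^rg_u(X_u)\,du\Big|\le C\|g\|_{\alpha',p}.$$
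Take $g=b^j-b^n$ and let $j\to\infty$. Fatou's lemma yields
$$\rho_n:=E\sup_{r\in[\delta,1]}\Big|\psi_r-\psi_\delta-\int_\delta^rb^n_u(X_u)\,du\Big|\le C\|b-b^n\|_{\alpha',p}\to0.$$

*The square-root bound.* Put $Z=\sup_{[s,t]}|\psi-\varphi|$. It is integrable, because $\rho_n<\infty$ and $b^n$ is bounded. Take $g=b^n$ and $A_I=a_I(\psi_u)-a_I(\varphi_u)$. Since $(1\wedge z)^2\le z$, (3.2) gives
$$|A_I|^2\le CZ\,|I|^{-H}\big(\Lambda_I(\psi_u)+\Lambda_I(\varphi_u)\big)^2.$$
By Cauchy–Schwarz, (4.1) and the identity $2\beta-H=1+2\varepsilon$,
$$EQ_k\le C(EZ)^{1/2}\,2^{-k\varepsilon}h^{1/2+\varepsilon},\qquad E\Sigma_k\le C2^{-k\varepsilon}h^{1+\varepsilon}.$$
Lemma 5 with $q=1$ now gives
$$EZ\le2\rho_n+C(EZ)^{1/2}h^{1/2+\varepsilon}+Ch^{1+\varepsilon}.$$
By Young's inequality, $EZ\le4\rho_n+Ch^{1+\varepsilon}$. ∎

## 5. A uniform gradient bound

Fix $t_1,\dots,t_k\in[0,1]$ and a $C^\infty$ function $f$ whose derivatives of each positive order are bounded. Put
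$$F(\varphi,w)=f(\varphi_{t_1},\dots,\varphi_{t_k},w_{t_1},\dots,w_{t_k}).$$
For a path $\zeta$, let $\Gamma_s(\zeta,y,w)$ be the path equal to $\zeta$ on $[0,s)$ and to $\Phi_{s,\cdot}(y,w)$ on $[s,1]$. For deterministic arguments with $w$ continuous, define
$$V_s(\zeta,y,w)=EF\big(\Gamma_s(\zeta,y,w+B^s),\,w+B^s\big),\qquad L=\sup_{s,\zeta,w}\operatorname{Lip}_yV_s(\zeta,y,w).$$
By Gronwall's lemma, $L<\infty$ for each $n$.

Let $\tilde B=w+B^s$ and $t\ge s$. If an adapted process $\varphi$ follows the flow $\Phi(\cdot,\tilde B)$ on $[t,1]$, then
$$E_tF(\varphi,\tilde B)=V_t(\varphi,\varphi_t,\tilde B-B^t).$$
The function $V_t$ depends on its first argument only through the values at times $t_j<t$, with Lipschitz constant controlled by $f$. Hence any two such processes satisfy
$$\big|E[F(\varphi,\tilde B)-F(\varphi',\tilde B)]\big|\le(L+C_f)\sup_{r\le t}E|\varphi_r-\varphi'_r|.\tag{5.1}$$

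**Proposition 12.** $L$ is bounded uniformly in $n$.

*Proof.* Fix $s,\zeta,w$ and $\tau\in(0,1]$. Put $\tilde B=w+B^s$ and $t=(s+\tau)\wedge1$. We switch off the drift on $[s,t]$: let $\varphi^{y,\tau}$ equal $\zeta$ on $[0,s)$, $y$ on $[s,t]$, and $\Phi_{t,\cdot}(y,\tilde B)$ on $[t,1]$. Put
$$\mathcal V(y)=V_s(\zeta,y,w),\qquad \mathcal V_\tau(y)=EF(\varphi^{y,\tau},\tilde B).$$
By (5.1) and Lemma 10,
$$\|\mathcal V-\mathcal V_\tau\|_\infty\le C(L+1)\tau^\gamma.\tag{5.2}$$

Take $\chi$ and $G$ from Lemma 7. For $r\in[t,1]$,
$$\Phi_{t,r}(y+z,\tilde B-z\chi)=z+\Phi_{t,r}(y,\tilde B).$$
This is trivial if $t=1$, and otherwise holds because $\chi=1$ on $[t,1]$. Therefore, for any constant $c_0$,
$$\mathcal V_\tau(y+z)-c_0=E\Big[\big\{F(\varphi^{y,\tau}+z\mathbf 1_{[s,1]},\tilde B-z\chi)-c_0\big\}\,e^{z\cdot G-\nu^2|z|^2/2}\Big].$$
Derivatives in $z$ of this expression involve no derivatives of $b^n$.

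Choose $c_0=F(\zeta\mathbf 1_{[0,s)}+y\mathbf 1_{[s,1]},w)$. At $z=0$, the expression in braces has $L^2$ norm at most $C$ by Lemma 10, and its $z$-derivatives are bounded. The $j$th derivative of the exponential at $z=0$ has $L^2$ norm at most $C_j\nu^j$. Thus
$$\|\nabla^j\mathcal V_\tau\|_\infty\le C_j\tau^{-Hj}\qquad(j\ge1).\tag{5.3}$$

The constants in (5.2) and (5.3) do not depend on $n,s,\zeta,w$. Since $\gamma>H$, Lemma 6 applies along every line in $\mathbb R^d$ and gives
$$L\le C+C(L+1)^{1-1/N}.$$
As $L$ is finite, this bounds it uniformly. ∎

## 6. Proof of Theorem 1

Write $X^n=\psi^n+B$.

**Existence.** By Lemma 10, (2.1) and Kolmogorov's criterion, the triples $(\psi^n,W,B)$ are tight in the space of continuous paths. Let $(\psi,W,B)$ be a subsequential limit in law, equipped with its completed natural filtration.

Independence of the future increments of $W$ from the past passes to the limit, and the law of $(W,B)$ is unchanged. So $W$ is a Brownian motion in this filtration and $B$ is its Volterra transform.

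The bound $[\psi^n]_{0,0,1}\le K_0$ also passes to the limit: test it against nonnegative bounded continuous functions of the past and use Fatou's lemma. It implies (A1) and (A2).

Choose $\alpha'<\alpha$ satisfying (1.3). Lemmas 8–10, with $\alpha'$ in place of $\alpha$, give for every smooth $g$
$$E\sup_t\Big|\psi^n_t-x-\int_0^tg_r(B_r+\psi^n_r)\,dr\Big|\le C\|b^n-g\|_{\alpha',p}.$$
The supremum is a continuous function of $(\psi^n,B)$. The same bound therefore holds for $\psi$, with $\|b-g\|_{\alpha',p}$ on the right. Taking $g=b^j$ shows that $\psi+B$ is a solution. It also shows that the choice of mollification is immaterial.

**Uniqueness in law.** Let $X=\psi+B$ be any admissible solution. Choose a partition $0=s_0<s_1=\delta<\dots<s_\ell=1$ with equal steps $h\le h_1$ after $\delta$. Put
$$\Theta^i=\Gamma_{s_i}(\psi,\psi_{s_i},B),$$
so that $\Theta^0=\psi^n$ and $\Theta^\ell=\psi$.

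The processes $\Theta^i$ and $\Theta^{i+1}$ agree up to $s_i$, and both follow the flow after $s_{i+1}$. For $i\ge1$, Proposition 11 bounds their difference on $[s_i,s_{i+1}]$. For $i=0$, admissibility and (3.6) give $\sup_{r\le\delta}E|\psi_r-\psi^n_r|\le C\delta^H$.

Apply (5.1) to each consecutive pair and use Proposition 12. We obtain
$$|EF(\psi,B)-EF(\psi^n,B)|\le C\big(\delta^H+C_\delta h^\varepsilon+h^{-1}e_n\big).\tag{6.1}$$
Let $n\to\infty$, then $h\to0$, then $\delta\to0$. The finite-dimensional distributions converge, and tightness gives assertion 2.

**Dimension one.** Fix $T\in[0,1]$ and take $F(\varphi,w)=\varphi_T$. The scalar flow is increasing in $y$. Hence, for $t\le T$ and $\mathcal F_t$-measurable $y,y'$,
$$E_t|\Phi_{t,T}(y,B)-\Phi_{t,T}(y',B)|=\big|E_t[\Phi_{t,T}(y,B)-\Phi_{t,T}(y',B)]\big|\le L|y-y'|.$$
Thus (5.1), with $\tilde B=B$, holds with the absolute value inside the expectation; for $t>T$ this is trivial. The same telescoping bounds $E|\psi_T-\psi^n_T|$ by the right side of (6.1), so $E|X_T-X^n_T|\to0$.

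Each $X^n$ is a fixed adapted functional of $B$. It follows that $X$ is strong, and that any two admissible solutions driven by $B$ coincide. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 2.** Take $p=\infty$ and $\alpha<0$ close to $0$. Then (1.3) holds because $H<1$.

Under either notion of solution, $\psi$ is Lipschitz with constant $\|b\|_\infty$. So (A1) holds, and by Lemma 8 each $X_r$ with $r>0$ has a density. Since $b^n_r\to b_r$ boundedly and almost everywhere,
$$E\int_0^1|b^n_r-b_r|(X_r)\,dr\to0.$$
Classical solutions are therefore exactly the admissible solutions, and Theorem 1 applies. ∎

**Proof of Corollary 3.** A finite measure satisfies $\|b\|_{-d/2,2}<\infty$. For these parameters, both inequalities in (1.3) read $H<1/(d+1)$. We show that a solution is admissible if and only if $\psi$ has finite variation.

Let $\mathcal T_t$ be the variation of $\psi$ on $[0,t]$, and let $f_n=P_{1/n}|b|\ge|b^n|$. The norms $\|f_n\|_{L^1}$ are uniformly bounded. By lower semicontinuity of variation, along a subsequence we have a.s., for all $s<t$,
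$$\operatorname{Var}_{[s,t]}\psi\le\liminf_n\int_s^tf_n(X_r)\,dr.\tag{7.1}$$
If (A2) holds, then (2.2) and (7.1) give
$$E\operatorname{Var}_{[s,t]}\psi\le C\int_s^tr^{-Hd}dr\le C(t-s)\,t^{-Hd}.\tag{7.2}$$
So admissible solutions have finite variation.

Conversely, assume $\mathcal T_1<\infty$ a.s. Following an idea of [ABLM, BLMy], we use the variation as a random control. Let $\bar\psi,\bar{\mathcal T}$ be $\psi,\mathcal T$ stopped when the continuous process $\mathcal T$ reaches $N$.

For a partition $(r_j)$ of $[s,r]$, telescope $f_n(B_r+\bar\psi_{r_j})$ and condition each increment on $\mathcal F_{r_{j+1}}$. This gives
$$E_sf_n(B_r+\bar\psi_r)\le C(r-s)^{-Hd}+E_s\sum_j\|\nabla P_{\sigma^2(r_{j+1},r)}f_n\|_\infty(\bar{\mathcal T}_{r_{j+1}}-\bar{\mathcal T}_{r_j}).$$
The gradient is at most $\|\nabla f_n\|_\infty\wedge C(r-r_{j+1})^{-H(d+1)}$, a bounded continuous function of $r_{j+1}$. Refining the partition yields
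$$E_sf_n(B_r+\bar\psi_r)\le C(r-s)^{-Hd}+CE_s\int_s^r(r-u)^{-H(d+1)}d\bar{\mathcal T}_u.$$
Integrate over $r\in[s,t]$ and apply (7.1) up to the stopping time:
$$E_s(\bar{\mathcal T}_t-\bar{\mathcal T}_s)\le C(t-s)^{1-Hd}+C(t-s)^{1-H(d+1)}E_s(\bar{\mathcal T}_t-\bar{\mathcal T}_s).$$
Absorb the last term on short intervals, concatenate, and let $N\to\infty$. We get $E_s(\mathcal T_t-\mathcal T_s)\le C(t-s)^{1-Hd}$. This proves (A2), and hence (7.2).

As the mesh of a partition of $[s,t]$ tends to zero,
$$2\sum_j(\mathcal T_{r_{j+1}}-\mathcal T_{r_j})(\mathcal T_t-\mathcal T_{r_{j+1}})\to(\mathcal T_t-\mathcal T_s)^2.$$
Conditioning and Fatou's lemma give $E(\mathcal T_t-\mathcal T_s)^2\le C(t-s)^{2-Hd}t^{-Hd}$. This implies (A1), since $2-Hd>1+H$.

Theorem 1 now applies. For $b=c\delta_0$ and $d=1$, every solution has monotone $\psi$, so finite variation is automatic. ∎

## 8. Proof of Theorem 4

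In this section $\|g\|=\|g\|_{\alpha,\infty}$, $\beta=1+\alpha/4$ and $\varepsilon=\beta-5/8>0$. For a random field $\xi$, put $\|\xi\|_*=\sup_x\|\xi(x)\|_2$. The heat semigroup contracts this norm. On a given time interval, put
$$[\zeta]=\sup_{u<v}(v-u)^{-5/8}\|\zeta_v-\mathcal S_{v-u}\zeta_u\|_*.$$
Let $U^{s,f}$ solve (1.2) with drift $b^n$, started from $f$ at time $s$.

**Step 1: sewing.** Fix $s<t$, $x\in\mathbb T$ and a smooth $g$. For $I=[u,v]\subset[s,t]$ and an $\mathcal F_u$-measurable field $\xi$, put
$$a_I(\xi)=E_u\int_I\mathcal S_{t-r}\big[g(O_r+\mathcal S_{r-u}\xi)\big](x)\,dr.$$
Given $\mathcal F_u$, the variable $O_r(y)$ is Gaussian with variance at least $c\sqrt{r-u}$. Heat-kernel smoothing gives
$$|a_I(\xi)|\le C\|g\||I|^\beta,\qquad \|a_I(\xi)-a_I(\xi')\|_2\le C\|g\||I|^{\beta-1/4}\|\xi-\xi'\|_*.\tag{8.1}$$

Let $\zeta$ be adapted with $[\zeta]<\infty$. The Riemann sums of $A_I=a_I(\zeta_u)$ converge to $\int\mathcal S_{t-r}[g(O_r+\zeta_r)](x)\,dr$. Indeed, freezing $\zeta$ costs $O(|I|^{13/8})$ in $L^2$, and removing $E_u$ produces martingale differences of size $O(|I|)$. Moreover,
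$$R_I=E_u\big[a_{I_+}(\mathcal S_{m-u}\zeta_u)-a_{I_+}(\zeta_m)\big],\qquad \|R_I\|_2\le C\|g\|[\zeta]\,|I|^{1+\varepsilon}.\tag{8.2}$$
Lemma 5 yields
$$\Big\|\int_s^t\mathcal S_{t-r}\,g(O_r+\zeta_r)\,dr\Big\|_*\le C\|g\|(t-s)^\beta\big(1+[\zeta](t-s)^{3/8}\big).\tag{8.3}$$

For $\mathcal F_s$-measurable $f$, apply this to $\varphi=U^{s,f}-O$, for which $[\varphi]\le\|b^n\|_\infty<\infty$. Absorption on short intervals and concatenation give, uniformly in $n$ and $f$,
$$[\varphi]\le C,\qquad \|U^{s,f}_t-\mathcal S_{t-s}f-O^s_t\|_*\le C(t-s)^\beta.\tag{8.4}$$

**Step 2: the local error.** Let $U=\psi+O$ be admissible. Apply (8.3) to $b^j-b^n$ with some $\alpha'\in(-3/2,\alpha)$, and let $j\to\infty$. This shows that
$$\mathcal E^n_t=\psi_t-\mathcal S_tU_0-\int_0^t\mathcal S_{t-r}\,b^n(U_r)\,dr$$
satisfies $\rho_n:=\sup_t\|\mathcal E^n_t\|_*\to0$.

Put $\varphi=U^{s,U_s}-O$ and $Z=\sup_{t\in[s,s+h]}\|\psi_t-\varphi_t\|_*<\infty$. Then
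$$\psi_t-\varphi_t=\mathcal E^n_t-\mathcal S_{t-s}\mathcal E^n_s+\int_s^t\mathcal S_{t-r}\big[b^n(O_r+\psi_r)-b^n(O_r+\varphi_r)\big]dr.$$
Sew $A_I=a_I(\psi_u)-a_I(\varphi_u)$ with $g=b^n$. The geometric mean of the bounds in (8.1) gives $\|A_I\|_2\le CZ^{1/2}|I|^{1/2+\varepsilon}$. By (8.2) and (8.4), $\|R_I\|_2\le C|I|^{1+\varepsilon}$. Lemma 5 gives $Z\le2\rho_n+CZ^{1/2}h^{1/2+\varepsilon}+Ch^{1+\varepsilon}$, and therefore
$$\|U_{s+h}-U^{s,U_s}_{s+h}\|_*\le4\rho_n+Ch^{1+\varepsilon}.\tag{8.5}$$

**Step 3: the gradient bound.** Fix $T\in(0,1]$. For $s\le T$ and deterministic bounded $f$, put
$$V_s(f)=E\int_{\mathbb T}U^{s,f}_T,\qquad \bar V_s(f)=V_s(f)-\int_{\mathbb T}f.$$
By (8.4), $|\bar V_s|\le C$, and clearly $\bar V_T=0$. Let $L$ be the supremum over $s$ of the Lipschitz constants of $V_s$ for the $L^2(\mathbb T)$ norm. It is finite by Gronwall's lemma.

Fix bounded $f,e$ with $\|e\|_{L^2}=1$. For $\tau\in(0,1]$, let $t=(s+\tau)\wedge T$ and
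$$\mathcal V(\lambda)=V_s(f+\lambda e),\qquad \mathcal V_\tau(\lambda)=EV_t\big(\mathcal S_{t-s}(f+\lambda e)+O^s_t\big).$$
The Markov property and (8.4) give $\|\mathcal V-\mathcal V_\tau\|_\infty\le CL\tau^\beta$.

The function $\mathcal V_\tau$ is the sum of $\int(f+\lambda e)$ and an expectation of the bounded function $\bar V_t$. The latter vanishes if $t=T$. If $t<T$, shift the white noise by $\lambda\tau^{-1}\mathcal S_{r-s}e$ for $r\in[s,t]$. This shifts $O^s_t$ by $\lambda\mathcal S_\tau e$ and has Cameron–Martin norm at most $|\lambda|\tau^{-1/2}$. Differentiating the Cameron–Martin density gives
$$\|\mathcal V_\tau^{(j)}\|_\infty\le C_j\tau^{-j/2}\qquad(j\ge1).$$
Since $\beta>1/2$, Lemma 6 gives $L\le C+CL^{1-1/N}$. So $L$ is bounded uniformly in $n$.

**Step 4: conclusion.** The noise is additive and $b^n$ is smooth, so the parabolic comparison principle applies pathwise. It gives
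$$E\|U^{s,f}_T-U^{s,f'}_T\|_{L^1(\mathbb T)}\le V_s(f\vee f')-V_s(f\wedge f')\le L\|f-f'\|_{L^2(\mathbb T)}.$$
Partition $[0,T]$ into equal steps, $s_i=ih$, and telescope the fields $U_T^{s_i,U_{s_i}}$. Condition at $s_{i+1}$, then use the last bound and (8.5). We obtain
$$E\|U_T-U^{0,U_0}_T\|_{L^1(\mathbb T)}\le C\big(h^{-1}\rho_n+h^\varepsilon\big).$$
Let $n\to\infty$ and then $h\to0$. Every admissible solution is thus the limit of the same sequence of adapted functionals of the noise. By continuity, it is strong and pathwise unique. ∎
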